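\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs,hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{fact}[subsection]{Fact}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\def\calA{\mathcal{A}}\def\calB{\mathcal{B}}\def\calC{\mathcal{C}}
\def\calF{\mathcal{F}}\def\calI{\mathcal{I}}\def\calO{\mathcal{O}}
\def\calS{\mathcal{S}}\def\calT{\mathcal{T}}\def\calV{\mathcal{V}}
\def\gotha{\mathfrak{a}}\def\gothm{\mathfrak{m}}\def\gothl{\mathfrak{l}}
\def\CC{\mathbb{C}}\def\FF{\mathbb{F}}\def\QQ{\mathbb{Q}}
\def\TT{\mathbb{T}}\def\ZZ{\mathbb{Z}}
\def\scrI{\mathscr{I}}\def\bT{\mathbf{T}}\def\bU{\mathbf{U}}\def\bD{\mathbf{D}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
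\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator*{\ulim}{ulim}
\newcommand{\Frob}{\mathrm{Frob}}\newcommand{\cris}{\mathrm{cris}}
\newcommand{\rig}{\mathrm{rig}}

\begin{document}
\title{Flatness and automorphy of non-ordinary Galois representations of weight two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field and $p$ an odd prime unramified in $F$. We prove an automorphy lifting theorem and a potential automorphy theorem for representations $G_F\to\GSp_4(\overline\QQ_p)$ that are crystalline above $p$ with Hodge--Tate weights $0,0,1,1$, with no ordinarity hypothesis. The main step is to show that the Galois representations of sufficiently liftable torsion Hilbert--Siegel forms of weight two are finite flat at $p$, uniformly in a Taylor--Wiles system. As an application, the adjoint Bloch--Kato Selmer group of an abelian surface over $F$ without extra endomorphisms vanishes for all but finitely many $p$.
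\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about local-global compatibility at $p$ for \emph{torsion} Hilbert--Siegel modular forms of the non-cohomological weight two, and about its consequences for automorphy. The method of Calegari and Geraghty \cite{CG} calls for statements of this kind. For Hilbert modular varieties in weight one the problem was taken up by Emerton, Reduzzi and Xiao \cite{ERX}. There the expected representations are unramified at $p$, hence ordinary. Weight two for $\GSp_4$ is the weight of abelian surfaces. The expected condition at $p$ is now finite flatness, and a finite flat representation need not be ordinary.

Let $F$ be a totally real field of degree $d$, let $p>2$ be a prime unramified in $F$, and let $\epsilon$ be the $p$-adic cyclotomic character. We say that a continuous representation $\rho:G_F\to\GSp_4(\overline\ZZ_p)$ has \emph{weight two} if it is unramified almost everywhere, has multiplier $\epsilon^{-1}$, and is crystalline at each $v\mid p$ with Hodge--Tate weights $0,0,1,1$. We call $\rho$ \emph{automorphic} if it is the representation $\rho_\pi$ attached to a cuspidal representation $\pi$ of $\GSp_4/F$ of parallel weight two. For $v\nmid p$ let $N_v(\rho)$ be the monodromy operator at $v$. The condition that we impose on the residual image is \emph{vastness}, in the sense of \cite[Definition 7.5.6]{BCGP}; it holds if the image is $\GSp_4(\FF_p)$.

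To our knowledge, all earlier automorphy lifting theorems for $\GSp_4$ in irregular weight assume that $\rho$ is ordinary. Calegari and Geraghty \cite{CG2} proved a minimal theorem over $\QQ$, conditional in weight two on a vanishing conjecture. Boxer, Calegari, Gee and Pilloni used higher Hida theory to prove an unconditional theorem when $p$ splits completely and the unit roots of Frobenius are distinct modulo $p$ \cite{BCGP}. They later proved a classicality theorem for ordinary $p$-adic forms over $\QQ$ \cite{BCGP2}. We prove the following results, in which the Newton polygons above $p$ are arbitrary.

\begin{theorem}\label{TI:potential}
Let $\rho:G_F\to\GSp_4(\overline\ZZ_p)$ have weight two. Assume that $\bar\rho$ is vast and that $N_v(\rho)^2=0$ for all $v\nmid p$. Then $\rho|_{G_{F'}}$ is automorphic for some finite totally real Galois extension $F'/F$ unramified above $p$.
\end{theorem}

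\begin{theorem}\label{TI:lifting}
Let $\rho$ be as in Theorem \ref{TI:potential}. Suppose that $\bar\rho\simeq\bar\rho_\pi$, where $\pi$ has weight two and is unramified above $p$. Suppose that for each $v\nmid p$ the representation $\rho_\pi$ is pure at $v$, and that $N_v(\rho_\pi)$ and $N_v(\rho)$ have the same rank. Then $\rho$ is automorphic.
\end{theorem}

\begin{corollary}\label{CI:surfaces}
Let $A/F$ be an abelian surface with good reduction above $p$, such that $G_F$ acts on $A[p]$ with image $\GSp_4(\FF_p)$.
\begin{enumerate}
\item The Bloch--Kato Selmer group $H^1_f(F,\ad^0V_pA)$ is zero, where $\ad^0$ denotes the adjoint representation on $\mathfrak{sp}_4$.
\item Let $B/F$ be a modular abelian surface with good reduction above $p$. If $A[p]\simeq B[p]$, and $A$ and $B$ have the same potential toric rank at each finite place, then $A$ is modular.
\end{enumerate}
\end{corollary}

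The proofs are in \S\ref{S:proof potential}, \S\ref{S:proof lifting} and \S\ref{S:proof corollary}.

\begin{remark}
\begin{enumerate}
\item By Theorem \ref{TI:potential} the Frobenius eigenvalues of $\rho$ are algebraic. By Brauer induction its partial $L$-function is meromorphic on $\CC$.
\item The condition $N_v(\rho)^2=0$ excludes only regular nilpotent monodromy, and it holds for representations coming from abelian varieties.
\item The equality of ranks in Theorem \ref{TI:lifting} is a real restriction, absent from the ordinary theorem of \cite{BCGP}. We cannot change the monodromy type. Hence we do not remove ordinarity from the main theorem of \cite{BCGP2}, whose $2$--$3$ switch creates new primes of bad reduction.
\item If $\End(A_{\overline F})=\ZZ$, Corollary \ref{CI:surfaces}(1) applies to all but finitely many $p$, by Serre's open image theorem. Calegari, Geraghty and Harris \cite{CGH} proved an integral version for semistable modular surfaces over $\QQ$ and a density one set of ordinary primes.
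\item Like \cite{BCGP,BCGP2}, this paper uses Arthur's classification for $\GSp_4$ \cite{GT}. See the introduction of \cite{BCGP2} for its dependence on the twisted weighted fundamental lemma.
\end{enumerate}
\end{remark}

\subsection{Sketch of the proof of flatness for torsion forms}
Our local-global result is Theorem \ref{T:flat}. It concerns a weight two form modulo $p^s$ of Taylor--Wiles level. Its Galois representation is flat provided that the form lifts modulo $p^N$ to a form killed by a given power of the augmentation ideal. Here $N$ depends on the number of Taylor--Wiles primes, but not on the primes.

A power of the Hasse invariant makes such a form congruent to forms of large weight $k$. Their representations are crystalline, but as $k$ is unbounded this says little by itself. We give the forms of weight $k$ the integral structure of overconvergent forms, in the manner of \cite{Col,KL}. The Hecke operator at $p$ is then compact uniformly in $k$ and in the level, and one crystalline period survives in the limit, as in \cite{Ki1}.

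The doubling argument in weight one \cite{Wie,CG,ERX,CS} rests on the independence of $f$ and $U_pf$. We use the independence of $f,Uf,U^2f,U^3f$. A computation with Fitting ideals turns this into crystallinity, over non-reduced rings and with no condition on the eigenvalues (Lemma \ref{L:doubling}). For an eigenform in characteristic zero with distinct Satake parameters, the use of all four eigenvalues is due to Jorza \cite{Jor} and Mok \cite{Mok}. The independence need only be checked on forms killed by the augmentation ideal, and these are classical. Unlike \cite{ERX}, we need no Hecke operator at $p$ on the torsion forms themselves.

\subsection{Sketch of the proofs of Theorems \ref{TI:potential} and \ref{TI:lifting}}
We patch complexes as in \cite{CG} and complete at the characteristic zero point $\pi$, following \cite{KT,NT}. The representation $\pi$ occurs once in $H^0$ and $d$ times in $H^1$. A summand of the patched module in degree zero therefore has one generator and $d$ relations, so its codimension is at most $d$. By Theorem \ref{T:flat} it lives on the flat locus, which has codimension $d$. It is thus supported on a full component. We need neither Galois representations in higher degree nor a vanishing theorem modulo $p$.

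For potential automorphy we follow Taylor \cite{Tay}, but we must prescribe the monodromy of the auxiliary abelian variety at \emph{every} place. This is possible because the Baily--Borel boundary has codimension at least two, so Moret-Bailly's theorem can be applied on a complete curve.

\subsection{Organization of the paper}
Section \ref{Sec:models} fixes notation and recalls the results on Hilbert--Siegel varieties that we use. Section \ref{Sec:hecke} states the flatness theorem and proves the estimates on Hecke operators at $p$. The theorem is proved in Section \ref{Sec:flat}. Section \ref{Sec:automorphy} uses only its statement, and contains the applications.

\section{Integral models of Hilbert--Siegel modular varieties}\label{Sec:models}

We follow \cite{Lan1} and \cite{BCGP}. Much of \cite{BCGP} assumes that $p$ splits completely. We quote from it only material on automorphic representations, compactifications, prime-to-$p$ Hecke operators and Taylor--Wiles primes, for which it is enough that $p$ be unramified.

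\subsection{Setup}
Fix an isomorphism $\overline\QQ_p\simeq\CC$. Let $E/\QQ_p$ be a large finite extension, with integers $\calO$, uniformizer $\varpi$, residue field $\FF$ and ramification index $e\geq8$. Normalize the valuation of $\CC_p$ by $\val(p)=1$. For a finite place $v$ we write $G_v$ for the decomposition group, $q_v$ for the norm and $\Frob_v$ for a geometric Frobenius. For $v\mid p$ put $f_v=[F_v:\QQ_p]$. The character $\epsilon$ has Hodge--Tate weight $-1$.

For $v\mid p$, a finite $G_v$-module is \emph{flat} if its dual extends to a finite flat group scheme over $\calO_{F_v}$. A lattice has flat finite quotients exactly when it is crystalline with Hodge--Tate weights in $\{0,1\}$ \cite{FL}. Let $V$ be a representation of $G_v$ over a complete Noetherian local ring $R$ with finite residue field. Its \emph{flatness ideal} is the smallest ideal $\scrI\subset R$ such that the finite quotients of $V/\scrI V$ are flat. It is compatible with base change.

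\subsection{Modular forms and Hecke operators}\label{S:forms}
Let $K=\prod K_v\subset\GSp_4(\widehat\calO_F)$ be a neat open subgroup, hyperspecial above $p$. The Hilbert--Siegel variety $Y_K$ is smooth over $\calO$ of relative dimension $3d$. It is the quotient, by the action of units on polarizations, of a moduli space of abelian schemes of dimension $2d$ with an $\calO_F$-action, a prime-to-$p$ polarization and a level structure. Let $X_K$ be a smooth projective toroidal compactification, $D$ its boundary, and $\omega$ the determinant of the Hodge bundle. Put $S_k(K,R)=H^0(X_K,\omega^k(-D)\otimes R)$.

The cohomology of $\omega^k(-D)$ is independent of the cone decomposition and carries an action of the prime-to-$p$ Hecke algebra \cite[\S3]{BCGP}. The sheaf $\calO(-D)$ has no higher direct images on the minimal compactification \cite[Theorem 8.2.1.2]{Lan2}, where $\omega$ is ample. Hence $\omega^k(-D)$ is acyclic for large $k$.

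By a \emph{point} we mean an element $x\in Y_K(\calO_{\CC_p})$. It gives an abelian scheme $A_x$ and a free $\calO_{\CC_p}$-module $\omega_x$ of rank one, so that $\val f(x)$ is defined for $f\in S_k(K,E)$. For an isogeny $\phi:A_x\to A_{x'}$, let $\delta(\phi)$ be the valuation of $\phi^*:\omega_{x'}\to\omega_x$. It is the degree of $\ker\phi$ in the sense of \cite{Far}.

If $K_v$ is hyperspecial (we allow $v\mid p$), define operators on $S_k(K,E)$ by
\[
T_{v,1}f(x)=q_v^{-3}\sum_\phi\phi^*f(x'),\qquad T_{v,a}f(x)=q_v^{-6}\sum_\phi\phi^*f(x')\quad(a=0,2).
\]
For $T_{v,1}$, the kernel of $\phi$ runs over the maximal isotropic $\calO_F$-submodules of $A_x[v]$. For $T_{v,2}$ it runs over those of $A_x[v^2]$ of type $(\calO_F/v)^2\oplus\calO_F/v^2$. For $T_{v,0}$ it is $A_x[v]$. The Hecke polynomial is
\[
H_v(X)=X^4-T_{v,1}X^3+\big(q_vT_{v,2}+(q_v^3+q_v)T_{v,0}\big)X^2-q_v^3T_{v,0}T_{v,1}X+q_v^6T_{v,0}^2 .
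\]

\begin{fact}[{\cite[Theorems 3.5, 4.14]{Mok}, \cite[\S2.7, \S2.9]{BCGP}}]\label{F:galois}
Let $\pi$ be a cuspidal representation contributing to $S_k(K,\overline\QQ_p)$, with $k\geq2$ even. There is a semisimple representation $\rho_\pi$ such that $\rho_\pi(\Frob_v)$ has characteristic polynomial $H_v$ whenever $v\nmid p$ and $K_v$ is hyperspecial. Suppose that $\rho_\pi$ is irreducible. Then:
\begin{enumerate}
\item The transfer of $\pi$ to $\GL_4$ is cuspidal. The representation $\rho_\pi$ is symplectic with multiplier $\epsilon^{3-2k}\psi$, where $\psi$ has finite order and is unramified wherever $K_v$ contains $\calO_{F_v}^\times$.
\item For $v\nmid p$, the restriction $\rho_\pi|_{G_v}$ corresponds to $\pi_v$ up to semisimplification.
\item If $k\geq4$ and $v\mid p$, then $\rho_\pi|_{G_v}$ is crystalline with Hodge--Tate weights $0,k-2,k-1,2k-3$, and $\varphi^{f_v}$ has characteristic polynomial $H_v$.
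\end{enumerate}
\end{fact}

We say that $\pi$ has \emph{weight two} if $k=2$ and $\psi=1$. Since the spaces $S_2$ are defined over $\QQ$, automorphy of one member of a compatible system implies automorphy of all. By (2), $\pi_v$ is unramified if some $\ell$-adic member with $v\nmid\ell$ is unramified and pure at $v$. Through the transfer to $\GL_4$, automorphy passes up and down any solvable totally real extension over which the Galois representation stays irreducible (cf. \cite[Lemma 8.3.2]{BCGP}).

\begin{lemma}\label{L:theta}
Let $\pi$ have weight two, with $\rho_\pi$ irreducible and $\pi^K\neq0$. After enlarging $E$, there is an element $\Theta$ of the prime-to-$p$ Hecke algebra over $\calO$ that acts on each $H^j(X_K,\omega^2(-D))\otimes E$ as a nonzero multiple of an idempotent of rank $\binom dj$. For $j=0$ its image lies in $\pi$.
\end{lemma}

\begin{proof}
By Serre duality and \cite[Theorem 6.7]{Su}, these groups are computed by the relative Lie algebra cohomology of the space of automorphic forms. The transfer of $\pi$ is cuspidal. By the Jacquet--Shalika theorem, its Hecke eigenvalues therefore do not occur in the Eisenstein part.

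By \cite{GT}, the cuspidal representations with these eigenvalues are the members of the global $L$-packet of $\pi$, each with multiplicity one. The packet at a real place consists of two limits of discrete series. Their cohomology is one-dimensional, in degree $0$ and in degree $1$ respectively \cite[Theorem 3.2.1]{BHR}. The generalized eigenspace of $\pi$ in $H^j$ is thus $\bigoplus(\pi_f')^K\otimes\wedge^j\CC^d$, summed over the finite parts $\pi'_f$ in the packet. The nonzero $(\pi'_f)^K$ are pairwise non-isomorphic simple modules for the prime-to-$p$ Hecke algebra. Now apply the density theorem.
\end{proof}

\subsection{The Hasse invariant}
Let $h$ be the Hasse invariant, a section of $\omega^{p-1}$ modulo $p$, and let $\tilde h$ denote any local lift. For a point $x$ put $\eta(x)=\min(1,\val\tilde h(x))$.

The zero locus $Z$ of $h$ in $X_{K,\FF}$ is a divisor with no component in the boundary. It is reduced. Indeed, $h$ is the determinant of the map from the Hodge filtration to the quotient of $H^1_{\mathrm{dR}}$ by the conjugate filtration. So $Z$ is locally the pullback of a union of Schubert divisors in a product of Lagrangian Grassmannians. The conjugate filtration is horizontal, so the Kodaira--Spencer isomorphism makes this pullback transversal.

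For $m=1,2$ let $\calI_m\subset\calO_{X_K}$ be the ideal generated by the regular sequence $(\tilde h,\varpi^m)$.

\begin{lemma}\label{L:valuation}
A form $f\in S_k(K,E)$ is a section of $\calI_m^n\omega^k(-D)$ if and only if $\val f(x)\geq n\eta(x)$ at every point with $\eta(x)\leq m/e$.
\end{lemma}

\begin{proof}
The condition is clearly necessary. If it holds, the ordinary points show that $f$ is integral. The sheaf $\calO_{X_K}/\calI_m^n$ is Cohen--Macaulay with support $Z$. It is therefore enough to work in the completed strict local ring at one smooth interior point of each component of $Z$. There $\tilde h$ is part of a system of coordinates $(y,\tilde h)$, and $f=\sum_ja_j(y)\tilde h^j$. Cauchy's inequality on the circle $\val\tilde h=m/e$ gives $\val a_j(y)\geq(n-j)m/e$ for all $y$ in the open unit polydisc. Hence $\varpi^{m(n-j)}$ divides $a_j$ for $j\leq n$.
\end{proof}

\subsection{Some lattices of large weight}
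Fix $K$, and fix $j_0\geq1$ such that $\omega^k(-D)$ is acyclic on $X_K$ for $k\geq2+j_0(p-1)$. Put
\[
k_i=2+p^i(p-1),\qquad n_i=p^i-j_0,\qquad\calC_i=\calI_1^{n_i}\omega^{k_i}(-D).
\]
We consider only indices $i$ so large that $n_i\geq ei$. There are exact sequences
\[
0\to\calI_1^{n-1}\omega^k(-D)\xrightarrow{\ \varpi\ }\calI_1^n\omega^k(-D)\to h^n\cdot\omega^{k-n(p-1)}(-D)/\varpi\to0 .
\]
They show that $\calC_i$ is acyclic on $X_K$. The sheaves $\calC_i$ are defined at every level prime to $p$. The ideal $\calI_1^n$ is compatible with derived pullback along the maps in the prime-to-$p$ Hecke correspondences, so these act on the cohomology of $\calC_i$.

Since $p>2$, a congruence $a\equiv b$ modulo an element of valuation at least $1/2$ implies $a^{p^s}\equiv b^{p^s}\bmod p^s$. Two lifts of $h$ differ by a section of $(p/\varpi)\calI_1\omega^{p-1}$. If $p^s\mid t$, then $\tilde h^t$ is therefore well defined modulo $p^s\calI_1^t$. For $s\leq i\leq j$, multiplication by $\tilde h^{p^i}$ and $\tilde h^{p^j-p^i}$ gives maps
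\begin{equation}\label{E:transition}
\omega^2(-D)/p^s\longrightarrow\calC_i/p^s\longrightarrow\calC_j/p^s .
\end{equation}
They commute with the prime-to-$p$ Hecke operators. They are injective because $(\tilde h,\varpi)$ is a regular sequence.

\subsection{Auxiliary level structures}\label{S:auxiliary}
Let $\bar\rho:G_F\to\GSp_4(\FF)$ be absolutely irreducible with multiplier $\epsilon^{-1}$. Let $\calS$ be a finite set of finite places, containing those above $p$, outside which $\bar\rho$ is unramified and $K$ is hyperspecial. Let $\gothm$ be the maximal ideal attached to $\bar\rho$ in the algebra generated by the $T_{v,a}$ with $v\notin\calS$.

A \emph{Taylor--Wiles datum of level $n\geq1$} is a finite set $Q$ of places $v\notin\calS$ with $q_v\equiv1\bmod p^n$, at which $\bar\rho(\Frob_v)$ has four distinct eigenvalues in $\FF$, together with a choice of a diagonal conjugate of each $\bar\rho(\Frob_v)$. Let $K_0(Q)\subset K$ be the subgroup of Iwahori level at $Q$. Let $\Delta_Q$ be the maximal $p$-quotient of $\prod_{v\in Q}T^{\mathrm{ad}}(\calO_F/v)$, where $T^{\mathrm{ad}}$ is the diagonal torus modulo the centre. Let $K_1(Q)$ be the kernel of $K_0(Q)\to\Delta_Q$, and let $\gotha$ be the augmentation ideal of $\calO[\Delta_Q]$.

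The chosen conjugates determine a maximal ideal $\gothm_Q$ of the algebra generated by the $T_{v,a}$ with $v\notin\calS\cup Q$ and by the $U$-operators at $Q$ \cite[\S7.9]{BCGP}. Put
\[
S_2(Q,R)=S_2(K_1(Q),R)_{\gothm_Q},\qquad\Lambda_i(Q)=H^0(X_{K_1(Q)},\calC_i)_{\gothm_Q}.
\]

\begin{lemma}\label{L:control}
Let $\calF$ be $\omega^2(-D)$ or $\calC_i$. Then $R\Gamma(X_{K_1(Q)},\calF)_{\gothm_Q}$ is represented by a bounded complex $P$ of finite free $\calO[\Delta_Q]$-modules in non-negative degrees. The trace from level $K_0(Q)$ identifies $P^{\Delta_Q}$ with $R\Gamma(X_K,\calF)_\gothm$, compatibly with the Hecke operators away from $Q$ and with \eqref{E:transition}.

In particular $\Lambda_i(Q)$ is free over $\calO[\Delta_Q]$, of rank independent of $Q$, and $\Lambda_i(Q)/p^s=H^0(X_{K_1(Q)},\calC_i/p^s)_{\gothm_Q}$.
\end{lemma}

\begin{proof}
The groups $K_1(Q)$ and $K_0(Q)$ have the same central elements and the same unipotent elements. With the same cone decomposition, $X_{K_1(Q)}\to X_{K_0(Q)}$ is therefore an \'etale $\Delta_Q$-torsor. As $\calF$ is $\calO$-flat and pulled back from the base, its cohomology complex is perfect over $\calO[\Delta_Q]$, with derived invariants $R\Gamma(X_{K_0(Q)},\calF)$.

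Modulo $\varpi$, the Iwahori--Hecke algebra at $v\in Q$ is the group algebra of the extended affine Weyl group. The finite Weyl group has order prime to $p$ and permutes the eight diagonal conjugates of $\bar\rho(\Frob_v)$ simply transitively. So the trace is an isomorphism after localization (cf. \cite[Lemmas 2.4.36, 2.4.37]{BCGP}). The last assertions follow from the acyclicity of $\calC_i$ on $X_K$ and Nakayama's lemma.
\end{proof}

\subsection{Hecke algebras with Taylor--Wiles primes}\label{S:hecke algebras}
Let $\TT_Q$ be the closed subalgebra of $\prod_i\End\Lambda_i(Q)$ generated by $\Delta_Q$ and the $T_{v,a}$ with $v\notin\calS\cup Q$. Since $\bar\rho$ is absolutely irreducible and $p$ is odd, the representations of Fact \ref{F:galois} glue to a lift
\[
\rho_Q:G_F\longrightarrow\GSp_4(\TT_Q)
\]
of $\bar\rho$, unramified outside $\calS\cup Q$. At $v\in Q$ it is a sum of characters whose restrictions to inertia give the action of $\Delta_Q$ \cite[\S7.9]{BCGP}. Its multiplier $\nu_Q$ is unramified at $Q$.

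By \eqref{E:transition} we have $\TT_Q$-linear injections
\begin{equation}\label{E:injections}
S_2(Q,\calO/p^s)\hookrightarrow\Lambda_i(Q)/p^s\hookrightarrow\Lambda_j(Q)/p^s\qquad(s\leq i\leq j).
\end{equation}
On $S_2(Q,\calO/p^s)$ the character $\epsilon\nu_Q$ is unramified above $p$, because $\epsilon^{4-2k_i}\equiv1\bmod p^i$. The \emph{representation attached to} a form $f$ is $\rho_Q$ modulo the annihilator of $f$.

\section{Hecke operators at $p$ near the ordinary locus}\label{Sec:hecke}

We keep $K$ and $\bar\rho$ as in \S\ref{S:auxiliary}. Our main technical result is the following.

\begin{theorem}\label{T:flat}
Let $q\geq0$ and $r,s\geq1$. There is an integer $N\geq s$ with the following property. Let $Q$ be any Taylor--Wiles datum of level $N$ with $q$ elements, and let $f\in S_2(Q,\calO/p^N)$ be killed by $\gotha^r$. Then the representation attached to $f\bmod p^s$ is flat at every $v\mid p$.
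\end{theorem}

The proof is given in Section \ref{Sec:flat}. This section supplies its geometric input. Call an isogeny $\phi$ \emph{small} if $\delta(\phi)<1/2$.

\begin{lemma}\label{L:small}
Let $\phi:A_x\to A_{x'}$ be a small isogeny, with $\eta(x)\leq2/e$.
\begin{enumerate}
\item We have $\eta(x')=\eta(x)-(p-1)\delta(\phi)$ and $\phi^*\tilde h(x')/\tilde h(x)\equiv1\bmod p^{1/2}$.
\item If $\ker\phi$ is maximal isotropic in $A_x[p]$, then $\eta(x')=\eta(x)/p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose bases of $\omega_x$ and $\omega_{x'}$, and let $\phi^*$ be multiplication by $c$. Since $\phi$ commutes with Verschiebung, $c^p\tilde h(x')\equiv c\tilde h(x)\bmod p$. The ratio $\theta=c^{p-1}\tilde h(x')/\tilde h(x)$ thus satisfies $\val(\theta-1)\geq1-\eta(x)-\delta(\phi)>0$. So $\theta$ is a unit, which gives the formula for $\eta(x')$. In particular $\delta(\phi)\leq\eta(x)$, and hence $\val(\theta-1)\geq1/2$.

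(2) Let $\phi':A_{x'}\to A_x$ satisfy $\phi'\phi=p$. By Cramer's rule its differential vanishes modulo $p^{1-\delta(\phi)}$. Modulo this ideal $\phi'$ factors through Frobenius, and it has the same degree, so $A_x\simeq A_{x'}^{(p)}$. As $\eta(x)<1-\delta(\phi)$, we get $\eta(x)=p\eta(x')$.
\end{proof}

For $v\mid p$ put $\bT_v=q_v^3T_{v,1}$, and put $\bT=\prod_{v\mid p}\bT_v$.

\begin{proposition}\label{P:estimates}
Let $Q$ be any Taylor--Wiles datum, and write $\Lambda_i=\Lambda_i(Q)$.
\begin{enumerate}
\item The operator $\bT_v$ preserves $\Lambda_i$ and commutes with $\Lambda_i/p^s\to\Lambda_j/p^s$ for $s\leq i\leq j$.
\item The operator $\bT$ kills the cokernel of $\Lambda_i/p^i\to\Lambda_j/p^i$.
\item The operators $q_v^6T_{v,0}$ and $q_v^6T_{v,2}$ map $\Lambda_i$ into $p^{p^i}\Lambda_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\calV$ be the module of all functions $x\mapsto g(x)\in\omega_x^2[1/p]$, on the set of points with $\eta(x)\leq1/e$, such that $\val g(x)\geq-j_0\eta(x)$. Choose a lift $\tilde h(x)$ at each point. For $f$ of weight $k_i$ put $f^\flat=f/\tilde h^{p^i}$.

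By Lemma \ref{L:valuation}, an element $f\in\Lambda_i[1/p]$ lies in $\Lambda_i$ if and only if $f^\flat\in\calV$. We obtain injections $\Lambda_i/p^s\to\calV/p^s$, and for $s\leq i$ they are compatible with \eqref{E:injections}. Define
\[
\bU_vg(x)=\sum_{\phi\text{ small}}\phi^*g(x'),
\]
summed over the small isogenies occurring in $T_{v,1}$. This preserves $\calV$, since $\eta(x')\leq\eta(x)$. It now suffices to prove
\begin{equation}\label{E:TU}
(\bT_vf)^\flat\equiv\bU_vf^\flat\bmod p^i\calV\qquad(f\in\Lambda_i).
\end{equation}
A small isogeny contributes $\theta^{p^i}\phi^*f^\flat(x')$ to the left side, and $\theta^{p^i}\equiv1\bmod p^i$ by Lemma \ref{L:small}(1). Any other isogeny contributes a term of valuation at least $k_i/2-p^i/e\geq i$.

(2) Let $f\in\Lambda_j$ and $\eta(x)\leq2/e$. The value $\bT f(x)$ is a sum of terms $\phi^*f(x')$ with $\ker\phi$ maximal isotropic in $A_x[p]$. If $\phi$ is not small, the term has valuation at least $k_j/2\geq n_j\eta(x)$. If $\phi$ is small, then $\eta(x')\leq1/e$ by Lemma \ref{L:small}(2). The valuation is then at least
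\[
k_j\delta(\phi)+n_j\eta(x')\geq n_j\big((p-1)\delta(\phi)+\eta(x')\big)=n_j\eta(x).
\]
By Lemma \ref{L:valuation}, $\bT f$ is a section of $\calI_2^{n_j}\omega^{k_j}(-D)$. Consider a local generator $\varpi^{2a}\tilde h^{n_j-a}$ of $\calI_2^{n_j}$. It lies in $p^i\calI_1^{n_j}$ if $a\geq ei$, and in $\tilde h^{n_j-n_i}\calI_1^{n_i}$ if $a\leq n_i$. Since $n_i\geq ei$, the image of $\bT f$ in $\calC_j/p^i$ is a section of the subsheaf $\calC_i/p^i$. Apply Lemma \ref{L:control}.

(3) Each kernel that occurs contains a subgroup of index $q_v$ in $A_x[v]$. Hence $\delta(\phi)\geq2f_v-f_v\geq1$. Both operators thus send integral forms to $p^{k_i}$ times integral forms. Finally $\varpi^{n_i}\omega^{k_i}(-D)\subset\calC_i$ and $k_i-n_i/e\geq p^i$.
\end{proof}

Now take $Q=\emptyset$ and put $\Lambda_\infty=\varprojlim_s\varinjlim_i\Lambda_i(\emptyset)/p^s$. It contains $S_2(K,\calO)_\gothm$. Let $U_v$ denote the operator induced by $T_{v,1}$ on $\Lambda_\infty[1/p]$. The $U_v$ commute with each other.

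\begin{proposition}\label{P:classical}
\begin{enumerate}
\item The space $S_2(K,E)_\gothm$ lies in a finite-dimensional subspace of $\Lambda_\infty[1/p]$ on which all the $U_v$ act invertibly.
\item If $f_0,\dots,f_3\in S_2(K,E)_\gothm$ and $\sum_aU_v^af_a=0$, then every $f_a$ is zero.
\end{enumerate}
\end{proposition}

\begin{proof}
By the previous proof $\Lambda_\infty$ embeds in $\calV$. A form of weight two goes to its own values, and $U_v$ becomes $q_v^{-3}\bU_v$ by \eqref{E:TU}.

For $\eta(x)\leq1/e$, the group $A_x[v]$ has a canonical subgroup $C_x$ (\cite{Far}; see also \cite[\S3.1]{AIP}). It is a maximal isotropic $\calO_F$-submodule of degree at least $2f_v-\eta(x)$. It is the only subgroup of order $q_v^2$ with degree greater than $2f_v-1/2$. Let $\phi$ occur in $T_{v,1}$, with kernel $L$.
\begin{itemize}
\item If $L\cap C_x=0$ generically, then $\deg L\leq\deg(A_x[v]/C_x)\leq\eta(x)$. So $\phi$ is small, and $A_x[v]/L=C_{x'}$ by uniqueness.
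\item Otherwise $\deg L\geq\deg C_x-f_v>1/2$, so $\phi$ is not small.
\end{itemize}
Thus the restriction $g\mapsto g(x,C_x)$ of forms of Siegel parahoric level at $v$ carries the usual operator $U_v$ to ours. This restriction is injective, because the pairs $(x,C_x)$ fill a nonempty $p$-adically open subset of every geometric component.

We may therefore compute in $\pi_v$, for each $\pi$ contributing to $S_2(K,E)_\gothm$. The transfer of $\pi$ is cuspidal, hence generic, so no two roots of $H_v$ have ratio $q_v$. It follows that $\pi_v$ is an irreducible unramified principal series. Its Siegel parahoric invariants have dimension four. By the Bernstein presentation, they are generated from the spherical vector by the spherical Hecke algebra of the Siegel Levi subgroup. That algebra is generated over the spherical Hecke algebra of $\GSp_4$ by $U_v$, which is a root of $H_v$. So the translates of the spherical vector by $1,U_v,U_v^2,U_v^3$ form a basis. This proves (2). Since $H_v(0)\neq0$ and the $U_v$ commute, it also proves (1).
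\end{proof}

\section{Proof of Theorem \ref{T:flat}}\label{Sec:flat}

Fix $v\mid p$ and an embedding $\tau:F_v\to E$.

\subsection{Refined pairs}\label{S:refined}
For an $E$-representation $V$ of $G_v$, let $\bD(V)$ be the $\tau$-component of $D_\rig^\dagger(V)^\Gamma$, with its automorphism $\Phi=\varphi^{f_v}$. By \cite[Th\'eor\`eme 3.6]{Ber}, $D_\rig^\dagger(V)^\Gamma$ is a $\varphi$-stable subspace of $\mathrm{Fil}^0D_\cris(V)$. It has full dimension if and only if $V$ is crystalline with non-negative Hodge--Tate weights.

Let $B$ be a finite-dimensional commutative $E$-algebra and $V$ a representation on $B^4$. The functor $N\mapsto\bD(V\otimes_BN)$ on finite $B$-modules is left exact. Hence
\[
\bD(V\otimes_BN)=\Hom_B(J(V),N),\qquad J(V)=\bD(V\otimes_BB^*)^*,
\]
where $*$ denotes the $E$-dual. The $B[\Phi]$-module $J(V)$ is compatible with base change in $B$. It can be generated by four elements over $B$, since its fibres have dimension at most four.

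For $u\in B^\times$, we call $(V,u)$ \emph{refined} if the zeroth Fitting ideal of the $B$-module $J(V)/(\Phi-u)$ is zero. This property is preserved by base change. If $V$ is crystalline with non-negative weights, then $J(V)$ is free and dual to $\bD(V)$, by exactness of $D_\cris$. In that case $(V,u)$ is refined exactly when $\det(u-\Phi)=0$.

\begin{lemma}\label{L:doubling}
Let $A\subset B$ be finite-dimensional commutative $E$-algebras, and let $V$ be a representation on $A^4$. Suppose that $(V\otimes_AB,u)$ is refined and that $1,u,u^2,u^3$ are linearly independent over $A$. Then $V$ is crystalline with non-negative Hodge--Tate weights.
\end{lemma}

\begin{proof}
Choose a surjection $A^4\to J(V)$ and lift $\Phi$ to a matrix over $A$. Let $a\in A^4$ lie in the kernel. Then $a$ and the columns of $u-\Phi$ are relations for $J(V\otimes_AB)/(\Phi-u)$. The entries of $\mathrm{adj}(u-\Phi)\,a$ are $4\times4$ minors formed from these relations, so they vanish. But
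\[
\mathrm{adj}(u-\Phi)\,a=u^3a+u^2a_2+ua_1+a_0\qquad\text{with }a_0,a_1,a_2\in A^4 .
\]
Hence $a=0$. So $J(V)$ is free of rank four, and so is $\bD(V)$.
\end{proof}

\begin{lemma}\label{L:closed}
Let $R$ be a complete Noetherian local $\calO$-algebra with finite residue field, and $V$ a representation of $G_v$ on $R^4$. Let $N$ be a finite free $\calO$-module. Let $\alpha_i:R[U^{\pm1}]\to\End(N[1/p])$ be $\calO$-algebra maps with $\alpha_i(R)\subset\End N$, converging pointwise to $\alpha_\infty$. Let $B_i$ be the $E$-algebra generated by the image of $\alpha_i$. If $(V\otimes_RB_i,\alpha_i(U))$ is refined for all finite $i$, then it is refined for $i=\infty$.
\end{lemma}

\begin{proof}
Choose $b$ such that $\alpha_\infty$ maps $R[\gothm_R^b/p,\,p^bU,\,p^bU^{-1}]$ into $\End N$. The same holds for $\alpha_i$ when $i$ is large. Complete this ring $p$-adically and invert $p$, obtaining an affinoid algebra $\calA$. The maps $\alpha_i$ extend to $\calA$. They are uniformly bounded, so they converge pointwise on $\calA$.

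Twist $D_\rig^\dagger(V\otimes_R\calA)$ by the unramified rank one module on which $\varphi^{f_v}$ acts as $U^{-1}$. By \cite[Theorems 4.4.3, 4.4.5]{KPX}, its $(\varphi,\Gamma)$-cohomology is computed, compatibly with base change, by a complex $C^0\to C^1\to C^2$ of finite projective $\calA$-modules. Let $\mathcal J$ be the cokernel of the dual of $C^0\to C^1$.

For a finite-dimensional $\calA$-algebra $B$ and a finite $B$-module $N'$, we then have
\[
\Hom_\calA(\mathcal J,N')=H^0(C^\bullet\otimes_\calA N')=\bD(V\otimes_RN')^{\Phi=U}.
\]
So $\mathcal J\otimes_\calA B\simeq J(V\otimes_RB)/(\Phi-U)$. The $i$th pair is therefore refined exactly when $\alpha_i$ kills the Fitting ideal of $\mathcal J$. This condition passes to the limit.
\end{proof}

\begin{lemma}\label{L:slopes}
Let $\calB$ be a commutative $\calO$-algebra and $\bT\in\calB$. Let $L$ be a $p$-adically complete torsion-free $\calB$-module, and let $L_i$ be $\calB$-modules that are finite free over $\calO$. Suppose given $\calB$-linear injections $L_i/p^i\to L/p^i$ with cokernels killed by $\bT$. Then $\bT$ is compact on $L[1/p]$.

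Let $\sigma>0$ be a rational number that is not a slope of $\bT$. Let $N\subset L$ and $N_i\subset L_i$ be the submodules of vectors of slope less than $\sigma$. For large $i$ there are $\calO$-linear isomorphisms $N_i\simeq N$ under which the action of each $b\in\calB$ on $N_i$ converges to its action on $N$.
\end{lemma}

\begin{proof}
Lift the injections to $\calO$-linear maps $\iota_i:L_i\to L$. These are split injective and commute with $\calB$ modulo $p^i$. Choose $\bT_i:L\to\iota_iL_i$ with $\bT_i\iota_i=\iota_i\bT$ and $\bT_i\equiv\bT\bmod p^i$. This is possible on a complement of $\iota_iL_i$, by the hypothesis on cokernels. The $\bT_i$ have finite rank and tend to $\bT$ in norm, so $\bT$ is compact.

Consider the Banach algebra of operator-valued Laurent series in $\lambda$ that converge for $\val\lambda=\sigma$. In it $\lambda-\bT$ is a unit. The coefficient of $\lambda^{-1}$ in the inverse is $1-\mathrm{pr}$, where $\mathrm{pr}$ is the Riesz projector onto $N[1/p]$. Inversion is continuous, so the corresponding projectors $\mathrm{pr}_i$ of $\bT_i$ tend to $\mathrm{pr}$ in norm. The image of $\mathrm{pr}_i$ is $\iota_iN_i[1/p]$. Hence $\mathrm{pr}\circ\iota_i$ is a bijective isometry $N_i[1/p]\to N[1/p]$ for large $i$. Its commutator with $b$ tends to zero.
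\end{proof}

\subsection{End of the proof}
Suppose that Theorem \ref{T:flat} fails for some $q,r,s_0$. Then, for some $v\mid p$ and infinitely many $n$, there are data $Q_n$ of level $n$ with $q$ elements and forms $f_n\in S_2(Q_n,\calO/p^n)[\gotha^r]$ such that the representation attached to $f_n\bmod p^{s_0}$ is not flat at $v$.

Fix a non-principal ultrafilter on these $n$, and write $\ulim$ for ultraproducts, as in \cite{Sch}. Choose surjections $\ZZ_p^{2q}\to\Delta_{Q_n}$ with kernel in $p^n\ZZ_p^{2q}$, and write $\gotha$ also for the augmentation ideal of $\calO[[\ZZ_p^{2q}]]$. Let $R$ be the universal ring for $\GSp_4$-valued lifts of $\bar\rho|_{G_v}$, with no condition on the multiplier, and let $V$ be the universal lift. Through $\rho_{Q_n}$, the ring $R$ acts on all the modules in \eqref{E:injections}.

\medskip\noindent\underline{Step 1}: \emph{passage to the limit.} Put
\[
L_i=\varprojlim_s\ulim_n\,(\Lambda_i(Q_n)/p^s)[\gotha^r],\qquad W=\varprojlim_s\ulim_nS_2(Q_n,\calO/p^s)[\gotha^r].
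\]
For $n$ large in terms of $r$ and $s$, the $\gotha^r$-torsion in $(\calO/p^s)[\Delta_{Q_n}]$ is $\Hom(\calO[[\ZZ_p^{2q}]]/\gotha^r,\calO/p^s)$. By Lemma \ref{L:control}, $L_i$ is therefore finite free over $\calO$, and $L_i/p^s$ is the $s$th term of its defining limit.

Put $L=\varprojlim_s\varinjlim_iL_i/p^s$. Then $W\subset L$. By Proposition \ref{P:estimates}(1),(2), Lemma \ref{L:slopes} applies, with $\calB$ generated by $R$, $\ZZ_p^{2q}$ and the $\bT_w$ for $w\mid p$. Lemma \ref{L:control} also gives
\[
L[\gotha]=\Lambda_\infty,\qquad W[\gotha]=S_2(K,\calO)_\gothm .
\]
Since $\gotha^rW=0$, the module $W$ is finite free over $\calO$. By Proposition \ref{P:classical}(1) we may choose $\sigma$ in Lemma \ref{L:slopes} so that $W[\gotha]\subset N$. Let $U=q_v^{-3}\bT_v$. It is invertible on $N[1/p]$, because $\bT$ is.

\medskip\noindent\underline{Step 2}: \emph{the modules $L_i$ are crystalline.} Fix $i$. By \cite[Theorem 2.5.5]{Ki2}, there is a quotient of $R[1/p]$ whose points in finite $E$-algebras are the crystalline lifts with weights in $[0,2k_i-3]$. It carries a $\varphi$-module interpolating $D_\cris$.

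Each $\Lambda_i(Q_n)\otimes\overline\QQ_p$ is spanned by eigenforms. By Fact \ref{F:galois}(3), $R$ acts on it through this quotient, and $\det(X-\Phi)=H_v(X)$ there. After multiplication by a power of $p$ independent of $n$, these become identities between elements of $R$ and Hecke operators preserving $\Lambda_i(Q_n)$. So they hold on $L_i$. If $B_i$ is the image of $R[1/p]$ in $\End(N_i[1/p])$, then $V\otimes_RB_i$ is crystalline with non-negative weights, and $\det(X-\Phi)=H_v(X)$.

\medskip\noindent\underline{Step 3}: \emph{one period survives.} Identify $N_i$ with $N$ by Lemma \ref{L:slopes}. Write
\[
H_v(X)=X^4-T_{v,1}X^3+c_2X^2+c_3X+c_4\in B_i[X].
\]
As $i\to\infty$, the operator $T_{v,1}$ tends to the invertible operator $U$. The $c_a$ tend to zero, by Proposition \ref{P:estimates}(3). For large $i$ the map $u\mapsto T_{v,1}-c_2u^{-1}-c_3u^{-2}-c_4u^{-3}$ is thus a contraction on a small ball around $T_{v,1}$ in $B_i$. Its fixed point $u_i$ is a root of $H_v$, and $u_i\to U$.

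The pairs $(V\otimes_RB_i,u_i)$ are refined, by \S\ref{S:refined}. By Lemma \ref{L:closed}, so is $(V\otimes_RB_\infty,U)$, where $B_\infty$ is the $E$-algebra generated by $R$ and $U$ on $N[1/p]$.

\medskip\noindent\underline{Step 4}: \emph{all four periods survive.} Consider the map
\[
W[1/p]^{\oplus4}\longrightarrow N[1/p],\qquad(w_0,\dots,w_3)\longmapsto\sum_aU^a\,\mathrm{pr}(w_a).
\]
It commutes with $R$ and $\gotha$. By Proposition \ref{P:classical}(2) it is injective on the $\gotha$-torsion. Since $\gotha$ acts nilpotently, it is injective.

Let $A$ be the image of $R[1/p]$ in $\End(W[1/p])$, and let $B$ be the image of $B_\infty$ acting on $E[U]\,\mathrm{pr}(W)$. The injectivity shows that $A\subset B$ and that $1,U,U^2,U^3$ are linearly independent over $A$. By Lemma \ref{L:doubling}, $V\otimes_RA$ is crystalline with non-negative weights. Its multiplier is $\epsilon^{-1}$ on inertia (\S\ref{S:hecke algebras}), so the weights lie in $\{0,1\}$.

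The flatness ideal $\scrI\subset R$ therefore kills $W$. The sequence $(f_n)$ defines an element of $W$, and $\scrI$ is finitely generated. So $\scrI$ kills $f_n\bmod p^{s_0}$ for infinitely many $n$. This contradicts the choice of the $f_n$. \hfill\qed

\section{Results on the automorphy of representations of weight two}\label{Sec:automorphy}

\subsection{Local deformation rings}
From now on $R_v$ denotes the universal ring for $\GSp_4$-valued lifts of $\bar\rho|_{G_v}$ with multiplier $\epsilon^{-1}$. For $v\mid p$ let $\scrI_v\subset R_v$ be the flatness ideal. A \emph{component} means an irreducible component of $\Spec(R_v\otimes_\calO\overline\QQ_p)$. Conjugation by matrices congruent to the identity preserves each component.

\begin{lemma}\label{L:local p}
If $v\mid p$ and $\bar\rho|_{G_v}$ is flat, then $R_v/\scrI_v$ is formally smooth over $\calO$ of relative dimension $10+3f_v$. The same holds with $W(\FF)$ in place of $\calO$.
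\end{lemma}

\begin{proof}
We use Fontaine--Laffaille theory in weights $0,1$, which is compatible with Cartier duality \cite{FL}. A flat lift over an Artinian ring amounts to a free symplectic module of rank four for each embedding of $F_v$, a Lagrangian summand of each, and the divided Frobenius maps. After a choice of Lagrangian complements, the latter form an arbitrary collection of symplectic isomorphisms. All these data lift along surjections of Artinian rings. The dimension can be computed at a crystalline point, where it is $\dim\mathfrak{sp}_4$ plus $f_v$ times the dimension of the Lagrangian Grassmannian.
\end{proof}

\begin{lemma}\label{L:local l}
Let $v\nmid p$, and let $\rho_1,\rho_2$ be $\overline\ZZ_p$-points of $R_v$, with $\rho_1$ pure. Then $R_v[1/p]$ is regular of dimension $10$ at $\rho_1$. The component through $\rho_1$ contains $\rho_2$ in each of the following cases:
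\begin{enumerate}
\item both lifts are unramified;
\item $\bar\rho|_{G_v}$ is trivial, inertia acts unipotently in both lifts, and their monodromy operators have the same rank $t\leq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Purity gives $H^2(G_v,\ad^0\rho_1)=0$. The first assertion follows from this and the Euler characteristic formula. The unramified lifts form a polydisc, which proves (1).

In case (2), a generator of tame inertia acts by $1+N$ with $N^2=0$. The saturation $W$ of the image of $N$ is an isotropic summand of rank $t$, and $N$ is a nondegenerate element of $\Sym^2W$. Frobenius preserves $W$ and has multiplier $q_v$. The relation between Frobenius and inertia says exactly that $g=\Frob_v|_W$ fixes $N$.

We claim that the lifts with a given $W$ lie in the image of one polydisc. If $t\leq1$, then $g=1$ because $g\equiv1$, and $N$ is a free parameter. If $t=2$, then $\det g=1$ for the same reason. Identify $\Sym^2W$ with $\mathfrak{sl}(W)$. The Cayley transform $(g-1)(g+1)^{-1}$ is traceless and commutes with $N$. So it and $N$ have the form $aZ$ and $bZ$, with $a$, $b$ and the entries of $Z\in\mathfrak{sl}(W)$ in the maximal ideal of $\overline\ZZ_p$. Any such $a,b,Z$ satisfy the relation. In all cases the remaining coordinates of Frobenius, in the stabilizer of $W$ with multiplier $q_v$, are free. This proves the claim.

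The group $\Sp_4(\overline\ZZ_p)$ is transitive on the summands $W$. So some conjugate of $\rho_2$ lies on the component through $\rho_1$. This group is normally generated by its diagonal torus, which is divisible. It therefore acts trivially on the finite set of components.
\end{proof}

\begin{theorem}\label{T:main}
Let $\pi$ have weight two and be unramified above $p$. Assume that $\bar\rho=\bar\rho_\pi$ is vast and that $\rho_\pi$ is pure at every $v\nmid p$.
\begin{enumerate}
\item We have $H^1_f(F,\ad^0\rho_\pi)=0$.
\item Let $\rho$ be a lift of $\bar\rho$ of weight two. If $\rho|_{G_v}$ lies on the component through $\rho_\pi|_{G_v}$ for every $v\nmid p$, then $\rho$ is automorphic.
\end{enumerate}
\end{theorem}

\subsection{The patching argument}
We prove Theorem \ref{T:main}. Choose a neat $K$, hyperspecial above $p$, with $\pi^K\neq0$. Choose $\calS$ as in \S\ref{S:auxiliary}, containing the places where $\rho$ ramifies. Let $\Theta$ be as in Lemma \ref{L:theta}.

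Let $R_Q$ be the universal ring for deformations of $\bar\rho$ with multiplier $\epsilon^{-1}$, unramified outside $\calS\cup Q$. The representation $\rho_Q\otimes(\epsilon\nu_Q)^{-1/2}$ defines a map of $\calO[\Delta_Q]$-algebras $R_Q\to\TT_Q$. On forms of weight two the twisting character is unramified above $p$, so it does not affect flatness.

Framing at $\calS$ replaces $R_Q$ by $R_Q\widehat\otimes\calT$, where $\calT$ is a power series ring over $\calO$ in $11|\calS|-1$ variables. Since $\bar\rho$ is vast and odd, \cite[Corollary 7.6.3]{BCGP} gives an integer $q$ and, for each $n$, a datum $Q_n$ of level $n$ with $q$ elements and a surjection
\[
R_\infty:=\Big(\widehat\bigotimes_{v\in\calS}R_v\Big)[[x_1,\dots,x_g]]\twoheadrightarrow R_{Q_n}\widehat\otimes\calT,\qquad g=2q-4d+|\calS|-1 .
\]
These places are found by the Chebotarev theorem, so we may avoid those involved in $\Theta$. Put $S_\infty=\calT[[\ZZ_p^{2q}]]$, with augmentation ideal $\gotha_\infty$. Let $\scrI\subset R_\infty$ be generated by the $\scrI_v$ for $v\mid p$.

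Let $P_n$ be the $\calO$-dual of a minimal complex representing $R\Gamma(X_{K_1(Q_n)},\omega^2(-D))_{\gothm_{Q_n}}$. By Lemma \ref{L:control} its ranks are independent of $n$. The module $M_n=H_0(P_n)$ is dual to $S_2(Q_n,E/\calO)$. Represent $\Theta$ by a chain map of $P_n$. We patch as in \cite[\S6]{CG}, by taking ultraproducts of the $P_n\widehat\otimes\calT$ modulo each open ideal of $S_\infty$ and passing to the inverse limit. This gives:
\begin{itemize}
\item a bounded complex $P_\infty$ of finite free $S_\infty$-modules with an endomorphism $\Theta$, such that $P_\infty/\gotha_\infty$ is dual to $R\Gamma(X_K,\omega^2(-D))_\gothm$, compatibly with $\Theta$;
\item a map $S_\infty\to R_\infty$ and a compatible action of $R_\infty$ on $M=H_0(P_\infty)$, commuting with $\Theta$;
\item a surjection $R_\infty/\gotha_\infty\to R_\emptyset$, through which $R_\infty$ acts on $M/\gotha_\infty$.
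\end{itemize}

\emph{The ideal $\scrI$ kills $(M/\gotha_\infty^r)[1/p]$ for every $r$.} Given $s$, let $N$ be as in Theorem \ref{T:flat}. The dual form of that theorem says that $p^{N-s}\scrI$ kills $M_n/(\gotha^r,p^N)\widehat\otimes\calT$ for $n\geq N$. Hence it kills $M/(\gotha_\infty^r,p^N)$. On the torsion-free quotient $\overline M$ of $M/\gotha_\infty^r$ this gives $\scrI\overline M\subset p^s\overline M$. As $s$ is arbitrary, $\scrI\overline M=0$.

Let $\widehat S$ be the completion of $S_\infty[1/p]$ at $\gotha_\infty$. It is regular of dimension $2q+11|\calS|-1$. Let $P'$ be the direct summand of $P_\infty\otimes\widehat S$ on which $\Theta$ is invertible. Then $M'=H_0(P')$ is a summand of $M\otimes\widehat S$. It is stable under $R_\infty$ and killed by $\scrI$.

By Lemma \ref{L:theta}, a minimal model of $P'$ ends in $\widehat S^d\to\widehat S$. So $M'\simeq\widehat S/I$ for a proper ideal $I$ with $d$ generators, and Krull's theorem gives
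\[
\dim\widehat S/I\geq\dim\widehat S-d .
\]
The ring $R_\infty$ acts on the line $M'/\gotha_\infty$ through the point $x_\pi$ defined by $\rho_\pi$. In particular $x_\pi$ is a point of $R_\infty/\scrI$. Let $\widehat R$ be the completed local ring of $(R_\infty/\scrI)[1/p]$ there. By Lemmas \ref{L:local p} and \ref{L:local l}, it is regular of dimension
\[
10|\calS|+3d+g=\dim\widehat S-d .
\]
The action on $M'$ gives maps $\widehat S\to\widehat R\to\widehat S/I$ whose composite is the quotient map. Comparing dimensions, we find
\begin{equation}\label{E:RT}
\widehat R\simeq\widehat S/I .
\end{equation}

By \eqref{E:RT} we have $\widehat R/\gotha_\infty=E$. This ring surjects onto the completed local ring of $(R_\emptyset/\scrI)[1/p]$ at $\rho_\pi$. The tangent space of the latter contains $H^1_f(F,\ad^0\rho_\pi)$, which proves (1).

By \eqref{E:RT} again, $\widehat R$ acts faithfully on $M'$. So the support of $M$ contains the irreducible component of $\Spec(R_\infty/\scrI)[1/p]$ through $x_\pi$. For $E$ large, a completed product of local components is irreducible \cite[Lemma 3.3]{BLGHT}. By the hypothesis of (2) and Lemma \ref{L:local p}, this component therefore contains the point $x_\rho$ defined by $\rho$.

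Since $x_\rho$ kills $\gotha_\infty$, it lies in the support of $(M/\gotha_\infty)[1/p]$, which is dual to $S_2(K,E)_\gothm$. So a twist of $\rho$ by a character of finite $p$-power order comes from an eigenform of weight two. Twisting back proves (2). \hfill\qed

\subsection{Proof of Theorem \ref{TI:lifting}}\label{S:proof lifting}
Vastness depends only on the image of $G_F$ under $(\bar\rho,\epsilon)$. The largest subextension of $F(\bar\rho,\zeta_{p^\infty})$ unramified above $p$ is finite over $F$. Vastness thus persists over any Galois extension that is unramified above $p$ and linearly disjoint from this finite extension.

Choose such an extension that is totally real, solvable and split above $p$. We may arrange that, at each place not above $p$ where $\rho$ or $\rho_\pi$ ramifies, $\bar\rho$ becomes trivial and inertia becomes unipotent in both representations. Over this field Lemma \ref{L:local l} gives the hypothesis of Theorem \ref{T:main}(2). We conclude by solvable descent. \hfill\qed

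\begin{lemma}\label{L:MB}
Let $X/F$ be smooth, geometrically connected and of positive dimension. Assume that $X$ is open in a projective variety $\overline X$, with complement of codimension at least two. For each place $v$, let $L_v$ be $F_v$, $F_v^{\mathrm{nr}}$ or $\overline F_v$, and let $\Omega_v\subset X(L_v)$ be nonempty, open and Galois stable. Assume that for almost all $v$ we have $L_v=\overline F_v$ and $\Omega_v$ contains all integral points.

Then there are a finite Galois extension $F'/F$, linearly disjoint from any given finite extension, and a point $P\in X(F')$ with the following property. For every $v$, every $F$-embedding $F'\to\overline F_v$ lands in $L_v$ and sends $P$ into $\Omega_v$.
\end{lemma}

\begin{proof}
We use induction on $\dim X$. A curve $X$ is projective, so only finitely many of the conditions are non-trivial. The lemma is then Moret-Bailly's theorem, in the form of \cite[Proposition 2.1]{HSBT}.

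Let $\dim X\geq2$. Spread out $X\subset\overline X$ away from a finite set $\Sigma$ of places, so that the boundary has codimension at least two in every fibre. Let $\Sigma$ contain the infinite places and the places excepted in the statement. For each $v\in\Sigma$ choose a hypersurface over $F_v$, of a fixed large degree, that cuts $X$ transversally at a point of $\Omega_v$.

Weak approximation, the implicit function theorem and Bertini's theorem give a hypersurface section $X'\subset\overline X'$ over $F$ that meets $\Omega_v$ for $v\in\Sigma$. We may take $X'$ smooth and geometrically connected, with boundary of codimension at least two. For $v\notin\Sigma$, the special fibre of the closure of $\overline X'$ has dimension $\dim X-1$. It therefore has a point outside the boundary, and this lifts to an integral point of $X'(\overline F_v)$. So $X'$ meets every $\Omega_v$, and the induction hypothesis applies to it.
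\end{proof}

\subsection{Proof of Theorem \ref{TI:potential}}\label{S:proof potential}
Let $t_v\in\{0,1,2\}$ be the rank of $N_v(\rho)$, and put $t_v=0$ for $v\mid p$.

\medskip\noindent\underline{Step 1}: \emph{an induced surface.} Choose a totally real quadratic extension $F_0/F$, split above $p$ and wherever $t_v>0$. By strong approximation and Hilbert irreducibility, applied to the $j$-invariant, there is an elliptic curve $E_0/F_0$ such that:
\begin{itemize}
\item $j(E_0)$ has a pole at exactly $t_v$ places above each finite place $v$;
\item $E_0$ has good reduction above $p$ (after a quadratic twist);
\item the Galois image on $E_0[5]$ contains $\SL_2(\FF_5)$;
\item above one auxiliary split place, $E_0$ has one ordinary and one supersingular reduction.
\end{itemize}
The principally polarized surface $B_0=\mathrm{Res}_{F_0/F}E_0$ has potential toric rank $t_v$ at each $v$. The curve $E_0$ has no complex multiplication and is not geometrically isogenous to its conjugate. By the theorems of Serre and Faltings, for large $\ell$ the image of $G_{F(\zeta_{\ell^\infty})}$ on $B_0[\ell]$ is $\SL_2(\FF_\ell)\wr\ZZ/2$. So $B_0[\ell]^\vee$ is vast \cite[\S7.5]{BCGP}.

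Choose a totally real field $M$ in which $p$ is inert, such that $\bar\rho$ is defined over $\calO_M/p$. Choose a large prime $\ell$ split in $M$, and a prime $\gothl\mid\ell$ of $M$. We take $\ell$ unramified in $F_0$, with $\rho$ unramified and $B_0$ of good reduction above $\ell$.

\medskip\noindent\underline{Step 2}: \emph{an auxiliary abelian variety.} Put $B_1=B_0\otimes\calO_M$. Let $X/F$ classify abelian varieties $B$ of dimension $2[M:\QQ]$ with an $\calO_M$-action and a polarization of the same type as $B_1$, together with symplectic isomorphisms
\[
B[p]\simeq\bar\rho^\vee,\qquad B[\gothl]\simeq B_0[\ell].
\]
Geometrically $X$ is a connected Hilbert--Siegel variety for $M$. It is smooth, and its Baily--Borel boundary has codimension $2[M:\QQ]$. We impose the following open conditions.
\begin{itemize}
\item For $v\mid\infty$, let $\Omega_v=X(F_v)$.
\item For $v\mid p\ell$, let $\Omega_v\subset X(F_v^{\mathrm{nr}})$ be the locus of good reduction.
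\item For the other $v$, let $\Omega_v\subset X(\overline F_v)$ be the locus of potential toric rank $t_v[M:\QQ]$.
\end{itemize}
For $v\nmid p$, the variety $B_1$ gives a point of $\Omega_v$. At the real places this uses that all involutions of multiplier $-1$ are conjugate under $\Sp_4$.

Let $v\mid p$. By Lemma \ref{L:local p}, $\bar\rho^\vee|_{G_v}$ is the $p$-torsion of a principally polarized $p$-divisible group over $\calO_{F_v}$ with an $\calO_M$-action. By the solution of the integral Manin problem \cite{VW}, its geometric special fibre comes from an abelian variety with an $\calO_M$-action and a prime-to-$p$ polarization. By Serre--Tate theory this variety lifts to $W(\overline\FF_p)$ with the given $p$-divisible group. Rescale the polarization so that the pairings on the $p$-torsion agree, and apply a prime-to-$p$ isogeny so that it has the required type. The $\gothl$-torsion is constant, so we obtain a point of $X$ with good reduction over the completion of $F_v^{\mathrm{nr}}$. By approximation $\Omega_v$ is nonempty.

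Lemma \ref{L:MB} now gives a totally real Galois extension $F'/F$, unramified above $p\ell$, and a point $B\in X(F')$ satisfying all the local conditions. By linear disjointness we may assume that $\bar\rho$ and $B_0[\ell]^\vee$ remain vast over $F'$, and that the image of $G_{F_0F'}$ on $E_0[5]$ contains $\SL_2(\FF_5)$.

\medskip\noindent\underline{Step 3}: \emph{two applications of the lifting theorem.} An elliptic curve over a totally real field is modular if its mod $5$ representation is absolutely irreducible over the fifth cyclotomic extension \cite[Theorem 3]{FLS}. So $E_0$ is modular over $F_0F'$. By automorphic induction and descent to $\GSp_4$, the representation $H^1(B_0,\QQ_\ell)$ is automorphic over $F'$.

The representations attached to $B_0$ and $B$ are pure at all places away from the residue characteristic. Their monodromy operators above $v$ have rank $t_v$. By the remarks after Fact \ref{F:galois}, the corresponding automorphic representations, when they exist, are unramified above $p\ell$.

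Theorem \ref{TI:lifting} at the prime $\ell$ shows that the $\gothl$-adic representation of $B$ is automorphic. Hence so is its $p$-adic representation, which lifts $\bar\rho|_{G_{F'}}$. Theorem \ref{TI:lifting} at the prime $p$ then shows that $\rho|_{G_{F'}}$ is automorphic. \hfill\qed

\subsection{Proof of Corollary \ref{CI:surfaces}}\label{S:proof corollary}
Let $\rho=H^1(A_{\overline F},\ZZ_p)$. Since $\bar\rho$ is irreducible, a suitable multiple of the Weil pairing of any polarization is perfect. So $\rho$ has weight two. At $v\nmid p$ it is pure, and $N_v(\rho)$ has square zero and rank equal to the potential toric rank of $A$. The same holds for $B$ in (2), whose automorphic representation is unramified above $p$ by Fact \ref{F:galois}(2). Thus (2) is a case of Theorem \ref{TI:lifting}.

For (1), let $F'$ be as in \S\ref{S:proof potential}. Over $F'$ the representation $\bar\rho$ is vast, and $\rho=\rho_\pi$ with $\pi$ unramified above $p$. Theorem \ref{T:main}(1) gives $H^1_f(F',\ad^0V_pA)=0$. Restriction from $F$ to $F'$ is injective on these groups. \hfill\qed

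\begin{thebibliography}{99}
\bibitem{AIP} F. Andreatta, A. Iovita and V. Pilloni, \emph{$p$-adic families of Siegel modular cuspforms}, Ann. of Math. 181 (2015).
\bibitem{BLGHT} T. Barnet-Lamb, D. Geraghty, M. Harris and R. Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. RIMS 47 (2011).
\bibitem{Ber} L. Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. 148 (2002).
\bibitem{BHR} D. Blasius, M. Harris and D. Ramakrishnan, \emph{Coherent cohomology, limits of discrete series, and Galois conjugation}, Duke Math. J. 73 (1994).
\bibitem{BCGP} G. Boxer, F. Calegari, T. Gee and V. Pilloni, \emph{Abelian surfaces over totally real fields are potentially modular}, Publ. Math. IH\'ES 134 (2021).
\bibitem{BCGP2} G. Boxer, F. Calegari, T. Gee and V. Pilloni, \emph{Modularity theorems for abelian surfaces}, arXiv:2502.20645.
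\bibitem{CG} F. Calegari and D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).
\bibitem{CG2} F. Calegari and D. Geraghty, \emph{Minimal modularity lifting for nonregular symplectic representations}, Duke Math. J. 169 (2020).
\bibitem{CGH} F. Calegari, D. Geraghty and M. Harris, \emph{Bloch--Kato conjectures for automorphic motives}, arXiv:1907.08694.
\bibitem{CS} F. Calegari and J. Specter, \emph{Pseudorepresentations of weight one are unramified}, Algebra Number Theory 13 (2019).
\bibitem{Col} R. Coleman, \emph{$p$-adic Banach spaces and families of modular forms}, Invent. Math. 127 (1997).
\bibitem{ERX} M. Emerton, D. Reduzzi and L. Xiao, \emph{Unramifiedness of Galois representations arising from Hilbert modular surfaces}, Forum Math. Sigma 5 (2017), e29.
\bibitem{Far} L. Fargues, \emph{La filtration canonique des points de torsion des groupes $p$-divisibles}, Ann. Sci. \'ENS 44 (2011).
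\bibitem{FL} J.-M. Fontaine and G. Laffaille, \emph{Construction de repr\'esentations $p$-adiques}, Ann. Sci. \'ENS 15 (1982).
\bibitem{FLS} N. Freitas, B. V. Le Hung and S. Siksek, \emph{Elliptic curves over real quadratic fields are modular}, Invent. Math. 201 (2015).
\bibitem{GT} T. Gee and O. Ta\"ibi, \emph{Arthur's multiplicity formula for $\GSp_4$ and restriction to $\Sp_4$}, J. \'Ec. polytech. Math. 6 (2019).
\bibitem{HSBT} M. Harris, N. Shepherd-Barron and R. Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy}, Ann. of Math. 171 (2010).
\bibitem{Jor} A. Jorza, \emph{$p$-adic families and Galois representations for $\GSp(4)$ and $\GL(2)$}, Math. Res. Lett. 19 (2012).
\bibitem{KPX} K. Kedlaya, J. Pottharst and L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).
\bibitem{KT} C. Khare and J. Thorne, \emph{Potential automorphy and the Leopoldt conjecture}, Amer. J. Math. 139 (2017).
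\bibitem{Ki1} M. Kisin, \emph{Overconvergent modular forms and the Fontaine--Mazur conjecture}, Invent. Math. 153 (2003).
\bibitem{Ki2} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
\bibitem{KL} M. Kisin and K. F. Lai, \emph{Overconvergent Hilbert modular forms}, Amer. J. Math. 127 (2005).
\bibitem{Lan1} K.-W. Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, Princeton University Press, 2013.
\bibitem{Lan2} K.-W. Lan, \emph{Compactifications of PEL-type Shimura varieties and Kuga families with ordinary loci}, World Scientific, 2018.
\bibitem{Mok} C. P. Mok, \emph{Galois representations attached to automorphic forms on $\GL_2$ over CM fields}, Compos. Math. 150 (2014).
\bibitem{NT} J. Newton and J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem{Sch} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'ENS 51 (2018).
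\bibitem{Su} J. Su, \emph{Coherent cohomology of Shimura varieties and automorphic forms}, arXiv:1810.12056.
\bibitem{Tay} R. Taylor, \emph{Remarks on a conjecture of Fontaine and Mazur}, J. Inst. Math. Jussieu 1 (2002).
\bibitem{VW} E. Viehmann and T. Wedhorn, \emph{Ekedahl--Oort and Newton strata for Shimura varieties of PEL type}, Math. Ann. 356 (2013).
\bibitem{Wie} G. Wiese, \emph{On Galois representations of weight one}, Doc. Math. 19 (2014).
\end{thebibliography}

\end{document}
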